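\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbT}{\mathbb T}
\newcommand{\MinVol}{\operatorname{MinVol}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title{Minimal volume of products with spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the behaviour of Gromov's minimal volume under products. In every dimension $n\geq5$, we show that the minimal volume of $V\times S^k$, for any closed connected manifold $V$ and any $k\geq2$, is comparable to the absolute value of its Euler characteristic, with constants depending only on $n$. The same holds for the boundary of $W\times D^3$, for any compact connected $W$. In particular, the product of an odd-dimensional hyperbolic manifold with $S^2$ has zero minimal volume, and positivity of the minimal volume passes to products in dimension $n$ if and only if $n\leq4$. The proof cuts the fixed point set of a circle action into elementary pieces without changing the ambient manifold.
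\end{abstract}

\maketitle

{\small\tableofcontents}

\section{Introduction}

The subject of this paper is the behaviour of the minimal volume under products. We compute, up to factors depending only on the dimension, the minimal volume of the product of an arbitrary closed manifold with a sphere.

The minimal volume of a closed manifold $M$, introduced by Gromov \cite{Gromov}, is
$$
\MinVol(M)=\inf\{\Vol(M,g)\ :\ |\sec_g|\leq1\}.
$$
Up to dimensional constants, it dominates the Euler and Pontryagin numbers, by Chern--Weil theory, and the simplicial volume, by \cite{Gromov}. In the other direction, Cheeger and Gromov \cite{CG} showed that it vanishes when $M$ has a polarized F-structure, which is roughly a compatible family of locally defined, locally free torus actions.

In dimensions $n\geq5$ there is a wide gap between these two statements. Polarized structures have been constructed on connected sums of odd-dimensional manifolds which have them, by Soma \cite{Soma} and Gromov \cite[Appendix 2]{Gromov}, on many simply connected $5$-manifolds by Paternain and Petean \cite{PP1}, and on further families of examples, see \cite{Kotschick,Torres}. Paternain and Petean \cite{PP2} raised the possibility that every closed simply connected manifold of odd dimension $n\geq5$ has zero minimal volume.

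We are concerned with the following problem. \emph{Does the product of two closed manifolds of positive minimal volume have positive minimal volume?} It does if both factors have nonzero Euler characteristic, or if both have positive simplicial volume \cite{Gromov}. The first case left undecided is $V\times S^2$, where $V$ is a hyperbolic $3$-manifold. The lower bounds above all vanish for it. The rotation of $S^2$ collapses its volume with curvature bounded from below \cite[Theorem B]{PP1}. But this action is not locally free, and its fixed point set consists of two copies of $V$, which carry no F-structure at all. As far as we know, it was not known for any such $V$ whether $\MinVol(V\times S^2)$ vanishes.

We show that it always does. More generally, let $W$ be any compact connected manifold, with or without boundary, such that $M=\partial(W\times D^3)$ has dimension $n\geq5$. We prove that
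\begin{equation}\label{eq:main}
c_n\,|\chi(M)|\ \leq\ \MinVol(M)\ \leq\ C_n\,|\chi(M)|
\end{equation}
with positive constants depending only on $n$. This class of manifolds contains every product $V\times S^k$ with $k\geq2$. Nothing is assumed about orientability or about the fundamental group.

In particular, the vanishing suggested in \cite{PP2} holds after taking a product with $S^2$. We do not prove it without this factor, and that question remains open.

The paper is arranged as follows.

In Section 2 we define {\bf circle systems}, a convenient special kind of polarized structure. We prove a {\bf volume estimate} (Theorem \ref{thm:volume}) for manifolds which are covered by such a system outside some copies of a fixed {\bf block}. It is a variant of the collapsing theorem of \cite{CG}, with a bound that depends only on the block and on the number of copies.

In Section 3 we construct circle systems on the {\bf doubles} of elementary cobordisms (Proposition \ref{prop:double}).

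Section 4 contains the main idea, the {\bf cutting principle} (Theorem \ref{thm:cut}). The rotation of $W\times S^2$ fixes two parallel copies of $W$. Using the genus one Heegaard splitting of $S^3$, we cut these copies along any given hypersurface and join them to each other. The ambient manifold is unchanged, and the new fixed point sets are the doubles of the pieces.

In Section 5 we prove \eqref{eq:main} (Theorem \ref{thm:main}) and answer the product problem in every dimension (Corollary \ref{cor:product}).

All manifolds and maps are smooth, and corners are rounded in the usual way.

\section{Circle systems}

\subsection{Definitions}

\begin{defn}\label{def:system}
A {\bf circle system} on a compact manifold $M$ is a finite family of pairs $(\psi_i,Z_i)$. Here $\psi_i:M\to[0,1]$ is a smooth function, and $Z_i$ is a vector field on $U_i=\{\psi_i>0\}$ which generates a circle action on $U_i$. We require that:

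i) $Z_i\psi_j=0$ on $U_i$ for all $i,j$;

ii) $[Z_i,Z_j]=0$ on $U_i\cap U_j$;

iii) at each point $x$, the vectors $Z_i(x)$ with $x\in U_i$ are linearly independent.

The system {\bf covers} a subset of $M$ if at each point of this subset some $\psi_i$ equals $1$. It is {\bf complete} if it covers $M$.
\end{defn}

For a set $S$ of indices put $U_S=\bigcap_{i\in S}U_i$, with $U_\emptyset=M$. By i)--iii), the fields $Z_i$, $i\in S$, generate a locally free action of a torus $\bbT^S$ on $U_S$. A complete circle system therefore defines a polarized F-structure, which is a T-structure in the terminology of \cite{PP1}.

\begin{defn}
A {\bf block} is a compact manifold $K$ with boundary, together with a circle system consisting of a single pair $(\psi,Z)$, such that $\psi=1$ near $\partial K$ and $Z$ is tangent to $\partial K$.

A circle system on a closed manifold $M$ is {\bf complete outside $p$ copies of $K$} if there are disjoint submanifolds $K_1,\dots,K_p\subset M$ of codimension zero such that:

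i) the system covers $M\setminus\bigcup K_l$;

ii) on each $K_l$ all the functions $\psi_i$ but one vanish, and a diffeomorphism $K_l\cong K$ identifies the remaining pair with $(\psi,Z)$.
\end{defn}

\subsection{The volume estimate}

\begin{thm}[Volume estimate]\label{thm:volume}
Let $M$ be a closed $n$-manifold.

1) If $M$ has a complete circle system, then $\MinVol(M)=0$.

2) For each $n$-dimensional block $K$ there is a constant $C(K)$ such that $\MinVol(M)\leq C(K)\,p$ whenever $M$ has a circle system which is complete outside $p$ copies of $K$.
\end{thm}

Assertion 1) is a case of the theorem of Cheeger and Gromov \cite{CG}. We prove both assertions together, taking $p=0$ for the first.

\begin{proof}
\underline{Step 1}: \emph{An adapted metric.}

Call a metric \emph{adapted} if each $Z_i$ is a Killing field on $\{\psi_i>1/3\}$, and if at each point $x$ the vectors $Z_i(x)$ with $\psi_i(x)>1/3$ are orthonormal.

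Adapted metrics exist. Indeed, take a smooth function $a:[0,1]\to[0,1]$ equal to $0$ on $[0,1/4]$ and to $1$ on $[1/3,1]$. The functions
$$
\rho_S=\prod_{i\in S}a(\psi_i)\prod_{i\notin S}\big(1-a(\psi_i)\big)
$$
form a partition of unity, and $\rho_S$ is supported in $U_S$. On $U_S$ choose a $\bbT^S$-invariant metric $g_S$ for which the $Z_i$, $i\in S$, are orthonormal. To get one, average any metric and then redefine it along the orbits, keeping their orthogonal complement. On $\{\psi_i>1/3\}$ every $\rho_S$ is $Z_i$-invariant, and it vanishes unless $i\in S$. Hence $\sum\rho_Sg_S$ is adapted.

Fix once and for all an adapted metric $g_K$ on $K$. Fix also a closed $Z$-invariant collar of $\partial K$ near which $\psi=1$, and let $O\subset K$ be its complement. Take an adapted metric on $M$. In each $K_l$, interpolate between this metric and $g_K$ across the collar, using a $Z$-invariant function. The result is an adapted metric $g_0$ on $M$ which equals $g_K$ on each copy $O_l$ of $O$. Note that the system covers the compact set $M\setminus\bigcup O_l$.

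\underline{Step 2}: \emph{A family of metrics.}

Take a smooth function $b:[0,1]\to[0,1]$ equal to $0$ on $[0,1/2]$ and to $1$ on $[3/4,1]$. For $0<\varepsilon<1$ put
$$
u_i=1-(1-\varepsilon)\,b(\psi_i),\qquad w=\prod_iu_i,\qquad \eta_i=g_0(Z_i,\cdot),
$$
and define
\begin{equation}\label{eq:metric}
g_\varepsilon=w^{-2}\Big(g_0-\sum_i\big(1-u_i^{2n+2}\big)\,\eta_i\otimes\eta_i\Big).
\end{equation}
Since $u_i=1$ where $\psi_i\leq1/2$, and $g_0$ is adapted, this is a smooth Riemannian metric on $M$. Its volume density relative to $g_0$ is $w^{-n}\prod u_i^{n+1}=w$. We have $w\leq1$ everywhere, and $w\leq\varepsilon$ outside $\bigcup O_l$. Thus
\begin{equation}\label{eq:vol}
\Vol(M,g_\varepsilon)\leq p\Vol(K,g_K)+\varepsilon\Vol(M,g_0).
\end{equation}

\underline{Step 3}: \emph{The curvature.}

Fix $x\in M$ and let $S=\{i:\psi_i(x)>1/3\}$. Near $x$ we have $u_i=1$ for $i\notin S$, while the $Z_i$, $i\in S$, are commuting orthonormal Killing fields of $g_0$. Complete them to a local $g_0$-orthonormal frame by fields $X_a$ which commute with all of them. Such fields are obtained by choosing them on a small transversal and transporting them by the flows. Write
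$$
[X_a,X_b]=\sum_c\gamma_{ab}^cX_c+\sum_{i\in S}\gamma_{ab}^iZ_i .
$$
The fields $e_a=wX_a$ and $f_i=w\,u_i^{-n-1}Z_i$ form a $g_\varepsilon$-orthonormal frame. All the $u_j$ are invariant under all the $Z_i$, so
\begin{equation}\label{eq:brackets}
\begin{aligned}
{}[f_i,f_j]&=0,\\
[e_a,f_i]&=\Big(X_aw-(n+1)\frac{w}{u_i}X_au_i\Big)f_i,\\
[e_a,e_b]&=(X_aw)e_b-(X_bw)e_a+w\sum_c\gamma_{ab}^ce_c+w\sum_{i\in S}u_i^{n+1}\gamma_{ab}^if_i .
\end{aligned}
\end{equation}

By the Koszul formula, each curvature component in an orthonormal frame is a universal linear combination of two kinds of terms: products of two structure functions, and first derivatives of structure functions along the frame. The structure functions in \eqref{eq:brackets} are invariant under the $Z_i$, so their derivatives along the $f_i$ vanish. The functions $u_i$, $w$ and $w/u_i=\prod_{j\neq i}u_j$ are bounded in $C^2$ with respect to $g_0$, uniformly in $\varepsilon$. Since $e_a=wX_a$, the curvature of $g_\varepsilon$ is therefore bounded near $x$, uniformly in $\varepsilon$.

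Suppose moreover that $\psi_k(x)=1$ for some $k$. Then $u_k=\varepsilon$ on a neighbourhood of $x$ which does not depend on $\varepsilon$. There $X_au_k=0$, while $w$ and the functions $w/u_i$ with $i\neq k$ are $O(\varepsilon)$ in $C^2$. All the structure functions are then $O(\varepsilon)$ in $C^1$. By compactness, the curvature of $g_\varepsilon$ tends to zero uniformly on $M\setminus\bigcup O_l$.

\underline{Step 4}: \emph{Conclusion.}

If $p=0$, both the curvature and the volume tend to zero, which proves 1).

In general, the restriction of $g_\varepsilon$ to $O_l$ is the metric obtained by applying \eqref{eq:metric} to $(K,g_K)$. By Step 3 and the compactness of $\overline O$, it satisfies $|\sec|\leq\Lambda$, where $\Lambda\geq1$ depends only on the block and on the fixed choices made for it. For small $\varepsilon$ the same bound holds on all of $M$. Then $\Lambda g_\varepsilon$ has $|\sec|\leq1$. Letting $\varepsilon\to0$ in \eqref{eq:vol} gives
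$$
\MinVol(M)\leq\Lambda^{n/2}\Vol(K,g_K)\,p . \qedhere
$$
\end{proof}

\section{Doubles of elementary cobordisms}

For the rest of the paper we fix a smooth function $\beta:[0,1]\to[0,1]$ with
\begin{equation}\label{eq:beta}
\beta=1\ \text{on }[0,\tfrac12],\qquad \beta>0\ \text{on }[0,\tfrac23),\qquad \beta=0\ \text{on }[\tfrac23,1].
\end{equation}
For each $t$, one of $\beta(t)$ and $\beta(1-t)$ equals $1$. Both are positive only when $1/3<t<2/3$.

The {\bf double} of a compact manifold $C$ is the closed manifold
$$
DC=\partial(C\times[0,1]).
$$
An {\bf elementary cobordism} is obtained from $N\times[0,1]$, where $N$ is closed and possibly empty, by attaching one handle $D^r\times D^q$ to $N\times\{1\}$ along $S^{r-1}\times D^q$. A {\bf round elementary cobordism} is defined in the same way with a round handle $S^1\times D^r\times D^q$, attached along $S^1\times S^{r-1}\times D^q$.

\begin{prop}[Doubles]\label{prop:double}
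Let $C$ be an elementary cobordism of odd dimension, or a round elementary cobordism of any dimension. Then $DC$ has a complete circle system.
\end{prop}

\begin{proof}
\underline{Case a}: \emph{$C$ is an elementary cobordism and $r+q$ is odd.}

Turning $C$ upside down exchanges $r$ and $q$ and does not change $DC$. So we may assume that $r$ is even and $q$ is odd. If $r=0$, then $DC$ is the disjoint union of $N\times S^1$ and $S^q$, and it has a free circle action.

Let $r\geq2$. Choose an embedding $S^{r-1}\times D^q\subset N$ such that the handle is attached along $\{|y|\leq1/4\}$, where $y$ is the coordinate in the unit disc $D^q$. The manifold $C\times[0,1]$ is $N\times D^2$ with one $r$-handle attached. Hence
$$
DC=\big((N\times S^1)\setminus(S^{r-1}\times\Int\Delta)\big)\ \cup\ (D^r\times\partial\Delta),
$$
where $\Delta\subset\{|y|^2<1/4\}\times S^1$ is a smooth $(q+1)$-ball. We divide $DC$ into three parts:
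$$
E_0=\big(N\setminus(S^{r-1}\times\Int D^q)\big)\times S^1,\qquad
E_1=S^{r-1}\times\big((D^q\times S^1)\setminus\Int\Delta\big),\qquad
E_2=D^r\times\partial\Delta .
$$
Let $x$ be the coordinate in $D^r$. Define three pairs by the following table, whose entries are the values of $\psi_i$.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|ccc}
 & $E_0$ & $E_1$ & $E_2$\\ \hline
$Z_1$: rotation of $S^1$ & $1$ & $\beta(1-|y|^2)$ & $0$\\
$Z_2$: Hopf action on $S^{r-1}$ and $D^r$ & $0$ & $\beta(|y|^2)$ & $\beta(1-|x|^2)$\\
$Z_3$: Hopf action on $\partial\Delta\cong S^q$ & $0$ & $0$ & $\beta(|x|^2)$
\end{tabular}
\end{center}
Near the common boundaries of the parts, the functions are constant with matching values, so they are smooth. Each $Z_i$ generates a free circle action on $\{\psi_i>0\}$. The only overlaps are
$$
S^{r-1}\times\{\tfrac13<|y|^2<\tfrac23\}\times S^1
\qquad\text{and}\qquad
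\{\tfrac13<|x|^2<\tfrac23\}\times S^q .
$$
On each of them the two circles act on different factors and preserve the functions. By \eqref{eq:beta}, we obtain a complete circle system.

\underline{Case b}: \emph{$C$ is a round elementary cobordism.}

The description of $DC$ is the same, with $S^{r-1}$ and $D^r$ replaced by $S^1\times S^{r-1}$ and $S^1\times D^r$. Here $r,q\geq0$ are arbitrary, and $E_1$ is empty if $r=0$. Keep the first pair. Let $Z_2$ be the rotation of the new factor $S^1$, which acts freely on all of $E_1\cup E_2$. Let $\psi_2$ be as before on $E_0\cup E_1$, and equal to $1$ on $E_2$. These two pairs form a complete circle system.
\end{proof}

\begin{remark}
In Case a, a circle action with fixed points is replaced, near its fixed point set, by an action along that set. This device is already present in the connected sum constructions of \cite{Soma,Gromov}, and we shall use it again below. It requires the fixed point set to carry a polarized structure, which is what the next section arranges.
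\end{remark}

\section{The cutting principle}

\subsection{A model on $S^2\times[-1,1]$}

By the {\bf standard rotation} of $\bbR^3=\bbC\times\bbR$, of $S^2$ or of $D^3$ we mean the circle action $(\zeta,t)\mapsto(e^{i\theta}\zeta,t)$.

On $S^3=\{|z_1|^2+|z_2|^2=1\}\subset\bbC^2$, let $R_j$ be the circle action which multiplies $z_j$ by $e^{i\theta}$. Let $B_1$ and $B_2$ be small closed round balls centred at $(0,1)$ and $(1,0)$, with $B_j\subset\{|z_j|^2<1/4\}$. The ball $B_j$ is $R_j$-invariant. Put
$$
H=S^3\setminus\Int(B_1\cup B_2),\qquad H_j=H\cap\{|z_j|^2<2/3\}.
$$
The open sets $H_1$ and $H_2$ cover $H$, and have the following properties:
\begin{itemize}
\item $R_j$ acts on $H_j$. Its fixed point set is the arc $H\cap\{z_j=0\}$, which joins the two fixed points of $\partial B_j$. The action is free off this arc.
\item On $H_1\cap H_2=\{1/3<|z_1|^2<2/3\}$, the two circles generate a free action of $\bbT^2$.
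\end{itemize}

\begin{lemma}\label{lem:model}
There is a diffeomorphism $H\cong S^2\times[-1,1]$, taking $\partial B_1$ to $S^2\times\{-1\}$ and $\partial B_2$ to $S^2\times\{1\}$, which near $\partial B_j$ identifies $R_j$ with the standard rotation of $S^2$, for $j=1,2$.
\end{lemma}

\begin{proof}
Stereographic projection from $(0,1)$, followed by a dilation, identifies $S^3\setminus\Int B_1$ with the ball $\{|v|\leq3\}\subset\bbR^3$. It turns $R_1$ into the standard rotation.

The exponential map at $(1,0)$ gives an embedding $\iota$ of $\{|v|\leq2\}$ into the interior of this ball, which maps $\{|v|\leq1\}$ onto $B_2$ and turns the standard rotation into $R_2$. The reflection $(\zeta,t)\mapsto(\zeta,-t)$ commutes with the standard rotation, so we may assume that $\iota$ preserves orientation. By the disc theorem \cite{Palais}, some diffeomorphism of $\{|v|\leq3\}$, equal to the identity near the boundary, carries $\iota$ to the inclusion. This identifies $H$ with the shell $\{1\leq|v|\leq3\}$. Finally apply $v\mapsto(v/|v|,\,2-|v|)$.
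\end{proof}

The standard rotation of $S^2\times[-1,1]$ has two fixed arcs which run from one end to the other. The lemma replaces it by two local actions, with the same behaviour at the ends, whose fixed arcs turn back instead.

\subsection{Cutting the fixed point set}

\begin{defn}
A {\bf cutting} of a compact manifold $W$ is a decomposition $W=C_1\cup\dots\cup C_s$ into compact submanifolds of codimension zero with disjoint interiors, called the {\bf pieces}, such that
$$
\partial C_1\cup\dots\cup\partial C_s=N\sqcup\partial W .
$$
Here $N$ is a closed hypersurface in the interior of $W$, each component of which lies in exactly two different pieces. The pieces need not be connected.
\end{defn}

For a compact manifold $A$ with nonempty boundary, put
\begin{equation}\label{eq:block}
K_A=(A\times S^2)\ \cup\ \big(\partial A\times\overline{H_1}\big),
\end{equation}
where $\partial A\times S^2$ is glued to $\partial A\times\partial B_1$ by Lemma \ref{lem:model}. Let $\psi$ be $\beta(|z_2|^2)$ on the second part and $0$ on the first, and let $Z$ generate $R_2$. The boundary of $K_A$ is given by $|z_2|^2=1/3$, so $(K_A,\psi,Z)$ is a block.

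\begin{thm}[Cutting principle]\label{thm:cut}
Let $W$ be a compact manifold with a cutting, and let $M=\partial(W\times D^3)$.

1) If the double of every piece has a complete circle system, then so does $M$.

2) Suppose that $p$ of the pieces are pairwise disjoint copies of $A$ in the interior of $W$, and that the double of every other piece has a complete circle system. Then $M$ has a circle system which is complete outside $p$ copies of $K_A$.
\end{thm}

\begin{proof}
Call the $p$ copies of $A$ the \emph{exceptional} pieces. There are none in case 1).

\underline{Step 1}: \emph{One circle action for each piece.}

We have $M=(W\times S^2)\cup(\partial W\times D^3)$. Choose a bicollar $N\times[-1,1]$ in the interior of $W$, with the exceptional pieces on the negative side of their boundaries. By Lemma \ref{lem:model}, identify
$$
N\times[-1,1]\times S^2\ \cong\ N\times H\ \subset M .
$$
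Let $C_a'\cong C_a$ be the part of $C_a$ outside $N\times(-1,1)$. For a component $N'$ of $N$ lying in $C_a$, put $j=j(a,N')=1$ if $C_a$ is on its negative side, and $j=2$ otherwise. Define
$$
\Omega_a=(C_a'\times S^2)\ \cup\ \big((C_a\cap\partial W)\times D^3\big)\ \cup\bigcup_{N'\subset C_a}N'\times H_{j(a,N')} .
$$
These open sets cover $M$. By Lemma \ref{lem:model}, the standard rotations of $S^2$ and $D^3$ and the actions $R_j$ fit together into a smooth circle action on $\Omega_a$. Denote its generator by $Y_a$.

Different sets $\Omega_a$ meet only in $N\times(H_1\cap H_2)$, two at a time. There the two circles generate a free action of $\bbT^2$.

Define $\sigma_a:M\to[0,1]$ to be $\beta(|z_j|^2)$ on each part $N'\times H_j$ of $\Omega_a$, to be $1$ on the rest of $\Omega_a$, and to be $0$ outside $\Omega_a$. It is smooth, and $\{\sigma_a>0\}=\Omega_a$. Each $\sigma_a$ is invariant under each $Y_b$ on $\Omega_b$. At every point of $M$ some $\sigma_a$ equals $1$.

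\underline{Step 2}: \emph{The fixed point sets are doubles.}

The fixed point set $F_a$ of $Y_a$ consists of two copies of $C_a'$, one for each pole of $S^2$, joined by the product of $\partial C_a'$ with an arc. Over $\partial W$ this arc is the axis of $D^3$. Over $N'$ it is the fixed arc of $H_j$. The gluing maps are the identity on $\partial C_a'$, and hence
$$
F_a\cong DC_a .
$$

The action makes the normal bundle of $F_a$ a complex line bundle, and this bundle is trivial. Indeed, choose a nonzero tangent vector at each pole of $S^2$. Extend this pair of vectors to a nowhere zero normal field along each of the three model arcs. These choices, taken constant along $C_a'$ and $\partial C_a'$, give a nowhere zero section.

Thus $F_a$ has an invariant tubular neighbourhood $F_a\times D^2$ on which $Y_a$ is the rotation of $D^2$. We take it so thin that $\sigma_a=1$ on a neighbourhood of it, and that it misses the closures of all the other $\Omega_b$.

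\underline{Step 3}: \emph{The circle system.}

Let $\zeta$ be the coordinate in the unit disc $D^2$. For each piece $C_a$ which is not exceptional, take the following pairs:
\begin{itemize}
\item The pair $(\psi_a,Y_a)$, where $\psi_a=\beta(1-|\zeta|^2)$ on $F_a\times D^2$ and $\psi_a=\sigma_a$ elsewhere.
\item For each pair $(\varphi,Z)$ of a complete circle system on $F_a$, the function $\varphi(x)\beta(|\zeta|^2)$ on $F_a\times D^2$, extended by zero, with the field $Z$ acting on the first factor.
\end{itemize}

Outside the tubes, the conditions of Definition \ref{def:system} were checked in Step 1. Inside a tube, $Y_a$ acts on the second factor and is used only where $\zeta\neq0$, while the other fields act on the first factor. The functions $\psi_a$ and $\beta(|\zeta|^2)$ depend only on $|\zeta|$ there. So the conditions follow from those on $F_a$.

By \eqref{eq:beta}, this system covers $\{\sigma_a=1\}$ for every piece $C_a$ which is not exceptional. This proves 1).

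If $C_e$ is exceptional, then $\overline{\Omega_e}$ is a copy of the manifold \eqref{eq:block}. These copies are disjoint and miss all the tubes, and the system covers their complement. Each component $N'$ of $\partial C_e$ has a neighbouring piece $C_a$ which is not exceptional, and on $N'\times\overline{H_1}$ the pair $(\psi_a,Y_a)$ is the pair of the block $K_A$.

Finally, $\partial C_e$ may meet several pieces, in which case several pairs with disjoint supports are nonzero on $\overline{\Omega_e}$. To avoid this, add a small outer collar of $\partial C_e$ to the cutting as a new piece, before Step 1. Its double $\partial C_e\times S^1$ has a free circle action, and the other pieces keep their diffeomorphism types. Then only one pair is nonzero on $\overline{\Omega_e}$, and 2) follows.
\end{proof}

\begin{example}
Let $V$ be a closed orientable $3$-manifold, cut along a Heegaard surface $\Sigma$ of genus $g$. Step 1 divides $V\times S^2$ along $\Sigma\times\bbT^2$ into two parts, each with a circle action. Each fixed point set is a connected sum of $g$ copies of $S^1\times S^2$. The Heegaard gluing map, which carries all the complexity of $V$, now acts only on the factor $\Sigma$ of a region where the torus acts freely.
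\end{example}

\section{Products with spheres}

\subsection{The main theorem}

In even dimensions we use the following case of a theorem of Asimov \cite{Asimov}. \emph{A compact connected manifold of dimension at least $4$ and Euler characteristic zero can be built from the empty set by attaching finitely many round handles.}

\begin{thm}[Minimal volume and Euler characteristic]\label{thm:main}
For every $n\geq5$ there are constants $c_n,C_n>0$ with the following property. Let $W$ be a compact connected $(n-2)$-manifold, with or without boundary, and let $M=\partial(W\times D^3)$. Then
$$
c_n\,|\chi(M)|\ \leq\ \MinVol(M)\ \leq\ C_n\,|\chi(M)| .
$$
If $\chi(M)=0$, in particular if $n$ is odd, then $M$ has a polarized T-structure.
\end{thm}

\begin{proof}
The lower bound follows from the Chern--Gauss--Bonnet formula, whose integrand is bounded by a dimensional constant when $|\sec|\leq1$. For the rest, put $m=n-2$.

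\underline{Case a}: \emph{$n$ is odd.}

Choose a Morse function on $W$ whose critical points are interior and have distinct values, and which has $\partial W$ as its maximal level set if $\partial W\neq\emptyset$. Cut $W$ along one regular level between each two consecutive critical values. The pieces are elementary cobordisms of odd dimension $m$. By Proposition \ref{prop:double} and Theorem \ref{thm:cut}, the manifold $M$ has a complete circle system. By Theorem \ref{thm:volume}, $\MinVol(M)=0$.

\underline{Case b}: \emph{$n$ is even.}

Now $m\geq4$ is even, and closed $(m-1)$-manifolds have Euler characteristic zero. Hence
$$
\chi(M)=2\chi(W)-\chi(\partial W)=2\chi(W).
$$
Put $p=|\chi(W)|$. If $\chi(W)\geq0$, let $A=D^m$. If $\chi(W)<0$, let $A$ be a regular neighbourhood of a figure eight in $\bbR^m$. In both cases $p\,\chi(A)=\chi(W)$.

Embed $p$ copies of $A$ in disjoint balls in the interior of $W$, and remove their interiors. The remaining manifold $W'$ is connected, and $\chi(W')=\chi(W)-p\,\chi(A)=0$. By Asimov's theorem, $W'$ has a cutting into round elementary cobordisms. Together with the copies of $A$, these form a cutting of $W$.

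By Proposition \ref{prop:double} and Theorem \ref{thm:cut}, the manifold $M$ has a circle system which is complete outside $p$ copies of $K_A$. If $\chi(M)=0$, it is complete. Theorem \ref{thm:volume} gives
$$
\MinVol(M)\leq C(K_A)\,p=\tfrac12\,C(K_A)\,|\chi(M)| .
$$
For each $n$ there are only two choices of $A$, so the theorem is proved.
\end{proof}

\subsection{Consequences}

\begin{cor}[Products with spheres]\label{cor:spheres}
Let $V$ be a closed connected manifold. Let $M$ be $V\times S^k$ with $k\geq2$, or more generally the sphere bundle of a vector bundle over $V$ with three everywhere independent sections. If $n=\dim M\geq5$, then $M$ satisfies \eqref{eq:main}. In particular, for $\dim V\geq3$,
$$
\MinVol(V\times S^2)=0\quad\Longleftrightarrow\quad\chi(V)=0 .
$$
\end{cor}

\begin{proof}
Write the vector bundle as $E\oplus\bbR^3$, and let $W$ be the disc bundle of $E$. Then $M=\partial(W\times D^3)$.
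\end{proof}

\begin{cor}[The product problem]\label{cor:product}
There exist closed connected manifolds $V_1,V_2$ of positive dimensions adding up to $n$, with
$$
\MinVol(V_1)>0,\qquad \MinVol(V_2)>0,\qquad \MinVol(V_1\times V_2)=0,
$$
if and only if $n\geq5$.
\end{cor}

\begin{proof}
Let $n\geq5$ and take $V_2=S^2$. We use three facts from \cite{Gromov}. Closed oriented hyperbolic manifolds have positive simplicial volume. So does every closed oriented manifold which maps to one of them with nonzero degree. Positive simplicial volume implies positive minimal volume.

Let $V$ be a closed oriented hyperbolic manifold of dimension $n-2$. If $n$ is odd, take $V_1=V$. If $n$ is even, start from $V\#V$, whose Euler characteristic is even. A connected sum with $S^1\times S^{n-3}$ lowers the Euler characteristic by $2$, and one with $S^2\times S^{n-4}$ raises it by $2$. So we obtain a manifold $V_1$ with $\chi(V_1)=0$ and with a map of degree one to $V$. In both cases $\MinVol(V_1)>0$, while $\MinVol(V_1\times S^2)=0$ by Corollary \ref{cor:spheres}.

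Let $n\leq4$. The circle, the torus and the Klein bottle are flat, so they have zero minimal volume. Both factors must then be surfaces with nonzero Euler characteristic, and their product has positive minimal volume.
\end{proof}

\begin{remark}
The manifold $\partial(W\times D^3)$ has the same fundamental group as $W$ and retracts onto $W$. So Theorem \ref{thm:main} confirms the vanishing suggested in \cite{PP2} for a class of simply connected $n$-manifolds, $n$ odd, whose retracts include all compact simply connected $(n-2)$-manifolds.
\end{remark}

We end with two questions. The theorem is false with $D^1$ in place of $D^3$: the double of a punctured hyperbolic manifold of odd dimension has positive simplicial volume. Does it hold with $D^2$, that is, for all open books with trivial monodromy? And does Corollary \ref{cor:spheres} hold for every $S^2$-bundle? Our proof does not apply to these bundles, because the model of Lemma \ref{lem:model} is not invariant under their structure group.

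\end{document}
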